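\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{tikz-cd}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\kk}{\Bbbk}
\newcommand{\gfr}{\mathfrak{g}}
\newcommand{\slf}{\mathfrak{sl}}
\newcommand{\Vbf}{\mathbf{V}}
\newcommand{\Wbf}{\mathbf{W}}
\newcommand{\Kbf}{\mathbf{K}}
\newcommand{\Dbf}{\mathbf{D}}
\newcommand{\Vcal}{\mathcal{V}}
\newcommand{\Wcal}{\mathcal{W}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Mcal}{\mathcal{M}}
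\newcommand{\eps}{\epsilon}
\newcommand{\gen}{\mathrm{gen}}
\newcommand{\at}[1]{\langle #1\rangle}
\newcommand{\no}[1]{\mathopen{:}#1\mathclose{:}}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\hc}{hc}
\DeclareMathOperator*{\Res}{Res}

\begin{document}

\title[$W$-algebras as limits of deformed $W$-algebras]{Affine and classical $W$-algebras as limits of\\ deformed $W$-algebras in all types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the principal $W$-algebra of an arbitrary simple Lie algebra $\gfr$ is the limit of the deformed $W$-algebra $\Wbf_{q,t}(\gfr)$ as $q,t\to1$ with $t=q^\beta$. This holds for every $\beta\in\CC\cup\{\infty\}$. The values $0$ and $\infty$ give classical $W$-algebras with their Poisson brackets, and the other values give the affine $W$-algebras at all non-critical levels. The result extends a theorem of Choi and Suh on the Poisson algebras of type $A$. We first show that a deformed field is determined by its dominant part, which may be prescribed freely. We then lift each element of the undeformed algebra by means of a deformation of Zhu's product.
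\end{abstract}

\maketitle

\section{Introduction}

This paper determines the limit, as $q$ and $t$ tend to $1$, of the deformed $W$-algebra that Frenkel and Reshetikhin \cite{FR98} attached to a simple Lie algebra $\gfr$.

\subsection{History}
The classical $W$-algebra $\Wcal^{\mathrm{cl}}(\gfr)$ is the Poisson algebra produced by the reduction of Drinfeld and Sokolov \cite{DS}. Feigin and Frenkel quantized it to a family of vertex algebras $\Wcal^k(\gfr)$. The Miura map embeds these in a Heisenberg vertex algebra, and for generic $k$ the image is the common kernel of screening operators \cite{FF92,FF96a,FB}. Difference analogues of the Poisson algebras were introduced in \cite{FR96,FRS,SS}. Two-parameter quantizations were found in type $A$ in \cite{SKAO,AKOS,FF96b}, and $\Wbf_{q,t}(\gfr)$ was defined for all $\gfr$ in \cite{FR98} as the commutant of deformed screening operators.

In type $A$, the generators are the coefficients of a difference Miura operator, which degenerates to the differential one \cite{FR96,FF96b,AKOS}. Choi and Suh \cite[Theorem~1.2]{CS} recently gave this degeneration a precise form for the Poisson algebras. They expand the deformed algebra in a formal parameter $h$, single out the elements that have a limit, and prove that the limit is a surjective Poisson homomorphism onto the classical $W$-algebra of $\slf_N$. Their proof exhibits explicit preimages of the generators.

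For general $\gfr$, it is stated in \cite[Section~4.1]{FR98} that $\Wbf_{q,t}(\gfr)$ becomes the ordinary $W$-algebra as $q\to1$ with $t=q^\beta$. The argument given there is that the screening currents converge. For generic $\beta$ this shows that limits of deformed fields lie in the $W$-algebra. It does not show that every element is such a limit, since a kernel can grow under specialization. For $t=1$ the deformed algebra is the ring of $q$-characters \cite{FR99,FM}. Working with the Yangian version of this ring, Molev and Mukhin obtained generators of the classical $W$-algebras of types $B$, $C$ and $D$ from characters \cite{MM1}, and compared the two families of screening operators \cite{MM2}. We know of no earlier proof of surjectivity for general $\gfr$, even for generic $\beta$.

One obstacle has been the supply of deformed fields. Frenkel and Reshetikhin conjectured that every node of the Dynkin diagram carries a fundamental field without derivatives \cite[Conjecture~1]{FR98}. Bouwknegt and Pilch \cite{BP} found these fields in rank two. Assakaf \cite{As} recently constructed them in types $B$ and $C$ and at some nodes of $D_\ell$, $E_6$, $E_7$ and $F_4$; his list contains no node of $E_8$. In gauge theory, deformed fields appear as the $qq$-characters of Nekrasov \cite{N} and of Kimura and Pestun \cite{KP1,KP2}, and in general they contain derivatives.

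\subsection{Structure of deformed \texorpdfstring{$W$}{W}-algebras}
Fix $\eps=(\eps_1,\eps_2)\in\CC^2\setminus\{0\}$ and put
\begin{equation*}
q=e^{h\eps_1/2},\qquad t=e^{h\eps_2/2},\qquad \beta=\eps_2/\eps_1\in\CC\cup\{\infty\}.
\end{equation*}
Let $\Vbf_\eps$ be the space of normally ordered polynomials, over $\CC(\!(h)\!)$, in the fields $Y_i(az)^{\pm1}$ of \cite{FR98} and their derivatives, where $a\in q^\ZZ t^\ZZ$. The deformed $W$-algebra $\Wbf_\eps=\Wbf_{q,t}(\gfr)$ is a subspace of $\Vbf_\eps$, for which we give a definition that is uniform in $\beta$. For $\beta\notin\QQ\cup\{\infty\}$ it is exactly the commutant of the screening operators. For the remaining values it is the specialization of the generic commutant, just as $\Wcal^k(\gfr)$ at a special level is the specialization of the generic kernel.

Let $\Dbf_\eps\subset\Vbf_\eps$ be the subalgebra in which no inverses occur. In Section~\ref{subsec:integral} we define a projection $\Pi:\Vbf_\eps\to\Dbf_\eps$, called the dominant part.

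\begin{thm}[Theorem~\ref{thm:structure}]\label{thm:intro1}
For every simple Lie algebra $\gfr$ and every $\eps$, the map $\Pi:\Wbf_\eps\to\Dbf_\eps$ is bijective. Its inverse is computed by a finite recursion defined over $\CC[\eps_1,\eps_2][\![h]\!]$.
\end{thm}

In particular, every node $i$ carries a field with highest term $Y_i(z)$. These fields may contain derivatives, so we do not claim \cite[Conjecture~1]{FR98} in its literal form. Theorem~\ref{thm:intro1} is modelled on the description of $q$-characters by dominant monomials due to Frenkel and Mukhin \cite{FM}. Its proof is a reduction to rank two, a method used by Hernandez \cite{H} for $(q,t)$-characters.

\subsection{\texorpdfstring{$W$}{W}-algebras from deformed \texorpdfstring{$W$}{W}-algebras}
Let $\Vcal_\eps$ be the Heisenberg vertex algebra, and let $\Wcal_\eps\subset\Vcal_\eps$ be the Miura image of
\begin{equation}\label{eq:targets}
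\begin{cases}
\Wcal^k(\gfr)\ \text{ with } r^\vee(k+h^\vee)=\beta&\text{if }\beta\ne0,\infty,\\
\Wcal^{\mathrm{cl}}(\gfr)&\text{if }\beta=\infty,\text{ that is, }q=1,\\
\Wcal^{\mathrm{cl}}({}^L\gfr)&\text{if }\beta=0,\text{ that is, }t=1.
\end{cases}
\end{equation}
Here $r^\vee$ is the lacing number, $h^\vee$ is the dual Coxeter number, and ${}^L\gfr$ is the Langlands dual. Expansion in $h$ gives a map $\iota:\Vbf_\eps\to\Vcal_\eps(\!(h)\!)$. Following \cite{CS}, we let $\Vbf_h\subset\Vbf_\eps$ and $\Wbf_h\subset\Wbf_\eps$ consist of the fields whose expansion has no pole, and we define the limit to be the constant term.

\begin{thm}[Theorem~\ref{thm:main}]\label{thm:intro2}
For every simple Lie algebra $\gfr$ and every $\beta\in\CC\cup\{\infty\}$, the limit maps $\Wbf_h$ onto $\Wcal_\eps$, so that
\begin{equation*}
\Wbf_h/h\Wbf_h\cong\Wcal_\eps .
\end{equation*}
The limit respects operator products. For $\beta=0,\infty$ it respects Poisson brackets, and it remains surjective on the subalgebra of fields without derivatives.
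\end{thm}

\noindent The maps involved form a commutative diagram:
\begin{equation*}
\begin{tikzcd}[column sep=huge]
\Wbf_\eps\supset\Wbf_h\arrow[r,two heads,"\lim_{h\to0}"]\arrow[d,hook]&\Wcal_\eps\arrow[d,hook]\\
\Vbf_\eps\supset\Vbf_h\arrow[r,"\lim_{h\to0}"]&\Vcal_\eps .
\end{tikzcd}
\end{equation*}

The surjection of \cite{CS} is the case $\gfr=\slf_N$, $\beta=0$; see Example~\ref{ex:CS}. Theorem~\ref{thm:intro2} removes both the restriction on the type and the restriction to Poisson algebras. Our preimages are constructed recursively, and we do not obtain a closed formula for them like the one in \cite{CS}.

The proof uses no Miura operator. We first find deformed fields with prescribed eigenvalues on highest weight vectors. Their expansions have poles in $h$, and we remove the poles without changing the eigenvalues by using a deformation of the product $\circ$ of Zhu \cite{Zh}. To reach all levels at once we work over $\CC[\eps_1,\eps_2]$, as Braverman, Finkelberg and Nakajima \cite{BFN} do for undeformed $W$-algebras.

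\subsection{Organization of the paper}
Section~\ref{sec:algebras} introduces the undeformed and the deformed algebras. Section~\ref{sec:structure} proves Theorem~\ref{thm:intro1}, treating rank one, rank two and arbitrary rank in turn. In Section~\ref{sec:limit} we define the limit and the deformed Zhu product. Section~\ref{sec:main} contains the proof of Theorem~\ref{thm:intro2} and two examples. The computations with screening operators are collected in Appendix~\ref{app}.

\section{\texorpdfstring{$W$}{W}-algebras and deformed \texorpdfstring{$W$}{W}-algebras}\label{sec:algebras}

In this section, we recall the facts about $W$-algebras that will be used, and then define their deformations.

Let $\gfr$ have rank $\ell$, simple roots $\alpha_i$, fundamental weights $\omega_i$, weight lattice $\Lambda$, Weyl group $\mathsf W$ and Cartan matrix $C_{ij}=\langle\alpha_j,\alpha_i^\vee\rangle$. Long roots have squared length $2$, and $r_i=r^\vee(\alpha_i,\alpha_i)/2$. We write $\mu\le\lambda$ if $\lambda-\mu$ is a sum of simple roots. Let $P_1,\dots,P_\ell$ be homogeneous generators of $\CC[\omega_1,\dots,\omega_\ell]^{\mathsf W}$, of degrees $d_1,\dots,d_\ell$.

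Put $\Ocal=\CC[\eps_1,\eps_2]$. A \emph{parameter} $\eps$ is either a point of $\CC^2\setminus\{0\}$, in which case $\FF=\CC$, or the pair of indeterminates, in which case $\FF=\CC(\eps_1,\eps_2)$. The latter is called \emph{generic} and is indicated by the subscript $\gen$. We denote by $\ev$ the evaluation $\Ocal\to\FF$ and all maps induced by it.

\subsection{Affine and classical \texorpdfstring{$W$}{W}-algebras}
Let $\Vcal_\Ocal=\Ocal[\partial^nb_i\mid 1\le i\le\ell,\ n\ge0]$ be the Heisenberg vertex algebra with fields $b_i(z)=\sum_nb_i[n]z^{-n-1}$ and relations
\begin{equation}\label{eq:Heis}
[b_i[m],b_j[n]]=\eps_1\eps_2\,m\,r^\vee(\omega_i,\omega_j)\,\delta_{m+n,0}.
\end{equation}
It is graded by $\deg\partial^nb_i=n+1$, and $\Vcal_\Ocal^{\le d}$ is the part of degree at most $d$. The word \emph{weight} is reserved for elements of $\Lambda$. Put $\Vcal_\eps=\FF\otimes_\Ocal\Vcal_\Ocal$. If $\eps_1\eps_2=0$, this is a Poisson vertex algebra, whose bracket is \eqref{eq:Heis} without the factor $\eps_1\eps_2$.

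Let $\Wcal_\eps\subset\Vcal_\eps$ be the Miura image of the algebra \eqref{eq:targets}, and put $\Wcal_\Ocal=\Wcal_\gen\cap\Vcal_\Ocal$. We use the following standard facts; see \cite{FF92,FF96a}, \cite[Chapter~15]{FB} and \cite{Ar}.
\begin{enumerate}
\item[(W1)] For every parameter, $\Wcal_\eps$ is a graded vertex subalgebra with Hilbert series $\prod_{i}\prod_{n\ge d_i}(1-x^n)^{-1}$.
\item[(W2)] $\Wcal_\gen=\bigcap_i\ker Q_i$, where $Q_i=\Res_z\no{\exp\big(\eps_2^{-1}\sum_jC_{ji}\int b_j(z)\,dz\big)}$.
\item[(W3)] For every parameter, $\ev(\Wcal_\Ocal)\subset\Wcal_\eps$.
\end{enumerate}
Let us recall the reason for (W3). The algebra $\Wcal^k(\gfr)$ and its Miura map are defined over $\CC[k]$, and the map is injective at every level. Over $\eps_1\eps_2\ne0$ the spaces $\Wcal_\eps$ therefore form, in each degree, a subbundle with generic fibre $\Wcal_\gen$. At $\eps_1=0$ the operators $\eps_1^{-1}Q_i$ become the classical screening operators, whose common kernel is $\Wcal_\eps$. At $\eps_2=0$ the same applies to the dual screening operators, which also annihilate $\Wcal_\gen$.

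\subsection{Deformed Heisenberg algebra}
Fix a parameter and put
\begin{equation*}
\kk=\FF(\!(h)\!),\quad q=e^{h\eps_1/2},\quad t=e^{h\eps_2/2},\quad q_i=q^{r_i},\quad p_i=t/q_i,\quad\Gamma=q^\ZZ t^\ZZ\subset\kk^\times .
\end{equation*}
The matrix $C(q,t)$ has diagonal entries $p_i+p_i^{-1}$ and off-diagonal entries $[C_{ij}]_q$, where $[n]_q$ is the Laurent polynomial $(q^n-q^{-n})/(q-q^{-1})$. The series
\begin{equation*}
\mathsf m_{ij}(h)=\frac{(q_i-q_i^{-1})(t-t^{-1})}{h^2\eps_1\eps_2}\,\big(C(q,t)^{-1}\big)_{ij}\in\Ocal[\![h^2]\!]
\end{equation*}
is symmetric in $i,j$ and has constant term $r^\vee(\omega_i,\omega_j)$. The deformed Heisenberg algebra has relations
\begin{equation}\label{eq:qHeis}
[\mathsf b_i[m],\mathsf b_j[n]]=\eps_1\eps_2\,m\,\mathsf m_{ij}(hm)\,\delta_{m+n,0}.
\end{equation}
If $\eps_1\eps_2=0$, omitting this factor again defines a Poisson bracket. Set
\begin{equation*}
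\kappa_i=\eps_2\langle\omega_i,\rho^\vee\rangle-\eps_1r^\vee(\omega_i,\rho),\qquad
Y_i(z)=\no{\exp h\Big(\kappa_i+\sum_{n\in\ZZ}\mathsf b_i[n]z^{-n}\Big)},
\end{equation*}
where $\rho$ and $\rho^\vee$ are the Weyl vector and covector. These are the fields of \cite[Section~3.1]{FR98}, with $y_i[n]=h\mathsf b_i[n]$ for $n\neq0$.

\begin{defn}
The algebra of \emph{deformed fields} is the commutative algebra
\begin{equation*}
\Vbf_\eps=\kk\big[Y_{i,a}^{(n)},\,Y_{i,a}^{-1}\bigm|1\le i\le\ell,\ a\in\Gamma,\ n\ge0\big],\qquad Y_{i,a}=Y_{i,a}^{(0)} .
\end{equation*}
An element $F$ defines a normally ordered field $F(z)$, in which $Y_{i,a}^{(n)}$ is the coefficient of $(x-a)^n$ in $Y_i(xz)$. We give $Y^{(n)}_{i,a}$ weight $\omega_i$ and write $F_\mu$ for the component of weight $\mu$. The subalgebra generated by the variables with first index different from $i$ is denoted by $\Vbf_\eps^{\ne i}$.
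\end{defn}

Thus we use $z\partial_z$ where \cite{FR98} writes $\partial_z$, so that all fields scale in the same way.

We write $F\at x$ for $F(xz)$, regarded as a $\Vbf_\eps$-valued Taylor series in $x$ at each point of $\Gamma$. An \emph{expression} in $x=(x_1,\dots,x_n)$ is a finite sum of products $F_1\at{x_1}\cdots F_n\at{x_n}$ with scalar factors in $\kk(x)$. Its \emph{coefficients} are the elements of $\Vbf_\eps$ obtained by expanding it at a point of $\Gamma^n$ as an iterated Laurent series, one variable after another. Multiplication by a nonzero rational function does not change the $\kk$-span of the coefficients. This span is therefore the span of the Taylor coefficients obtained after clearing denominators, and it does not depend on the order of the variables.

Wick's theorem puts the operator product $F_1(x_1z)\cdots F_n(x_nz)$ into normally ordered form. We write the result as a finite sum
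\begin{equation}\label{eq:Wick}
F_1\at{x_1}*\cdots*F_n\at{x_n}=\sum_\alpha f_\alpha(x)\,F_{\alpha1}\at{x_1}\cdots F_{\alpha n}\at{x_n},\qquad f_\alpha\in L:=\kk(\!(x_1)\!)\cdots(\!(x_n)\!),
\end{equation}
and regard it as an element of $L\otimes\Vbf_\eps^{\otimes n}$. With $Y_i=Y_{i,1}$, it is determined, by multiplicativity and differentiation, from
\begin{equation*}
Y_i\at x*Y_j\at y=f_{ij}(y/x)\,Y_i\at xY_j\at y,\qquad f_{ij}(x)=\exp\Big(h^2\eps_1\eps_2\sum_{m>0}m\,\mathsf m_{ij}(hm)x^m\Big).
\end{equation*}

\subsection{Deformed \texorpdfstring{$W$}{W}-algebra}
Define
\begin{equation*}
A_{i,a}=Y_{i,ap_i}Y_{i,a/p_i}\prod_{j\ne i}\ \prod_{s=0}^{-C_{ji}-1}Y_{j,\,aq^{C_{ji}+1+2s}}^{-1},\qquad A_i=A_{i,1},\qquad U_i=Y_{i,1}\big(1+A_{i,p_i}^{-1}\big).
\end{equation*}
The contraction of $Y_i\at x$ with $A_j\at y^{-1}$ is $1$ for $j\ne i$. For $j=i$ it is, in either order, an expansion of $\zeta_i(y/x)$, where
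\begin{equation*}
\zeta_i(x)=\frac{(1-q_itx)(1-q_i^{-1}t^{-1}x)}{(1-p_ix)(1-p_i^{-1}x)}=\zeta_i(x^{-1}).
\end{equation*}
Put
\begin{equation}\label{eq:chi}
\begin{gathered}
\xi_i(x)=\zeta_i(p_ix)=\frac{(1-t^2x)(1-q_i^{-2}x)}{(1-p_i^2x)(1-x)},\\
\chi_{i,n}(x_1,\dots,x_n)=\prod_{k=1}^nY_i\at{x_k}\sum_{I\subset\{1,\dots,n\}}\ \prod_{k\notin I,\ l\in I}\xi_i(x_l/x_k)\prod_{l\in I}A_i\at{p_ix_l}^{-1}.
\end{gathered}
\end{equation}
The second term of $U_i$ is $Y_{i,p_i^2}^{-1}$ times a monomial in $\Vbf^{\ne i}_\eps$, so its self-contraction is $f_{ii}\xi_i\xi_i^{-1}=f_{ii}$. Hence
\begin{equation}\label{eq:Uproduct}
U_i\at{x_1}*\cdots*U_i\at{x_n}=\prod_{k<l}f_{ii}(x_l/x_k)\cdot\chi_{i,n}(x_1,\dots,x_n).
\end{equation}

\begin{defn}\label{def:W}
Let $\Kbf_i\subset\Vbf_\eps$ be the $\Vbf_\eps^{\ne i}$-span of the coefficients of the $\chi_{i,n}$, $n\ge0$. The \emph{deformed $W$-algebra} is $\Wbf_\eps=\bigcap_i\Kbf_i$.
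\end{defn}

An \emph{$i$-block} is an expression of the form
\begin{equation*}
\Theta(y)=\Delta(y)\,\chi_{i,m}(y_1,\dots,y_m)\prod_{k=m+1}^{m'}Y_{j_k}\at{y_k}^{\pm1},\qquad\Delta(y)=\prod_{1\le k\ne l\le m}(y_k-y_l)(y_k-p_i^2y_l),
\end{equation*}
with all $j_k\ne i$. Its scalar factors are polynomials, and $\Kbf_i$ is the $\kk$-span of the Taylor coefficients of $i$-blocks. The next lemma is the form in which we use fusion of fields; compare \cite{FR97}.

\begin{lem}\label{lem:fusion}
Let $F_1,\dots,F_n\in\Kbf_i$, and let $\psi:L\to\kk(x)$ be $\kk(x)$-linear. If each $f_\alpha$ in \eqref{eq:Wick} is replaced by $\psi(f_\alpha)$, then all coefficients of the resulting expression lie in $\Kbf_i$.
\end{lem}

\begin{proof}
We may assume that $F_k$ is a Taylor coefficient of an $i$-block $\Theta_k(y^{(k)})$. Up to a power of $x_k$, the same coefficient of $\Theta_k(x_ky^{(k)})$ is $F_k\at{x_k}$. The contractions computed above give
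\begin{equation*}
\Theta_1(x_1y^{(1)})*\cdots*\Theta_n(x_ny^{(n)})=g(x,y)\,\Theta(x_1y^{(1)},\dots,x_ny^{(n)})
\end{equation*}
for an $i$-block $\Theta$. The scalar $g$ is a product of factors $f_{jj'}^{\pm1}$ and of inverses of factors of $\Delta$, each linking two different groups of variables. Its Taylor coefficients in $y$ therefore lie in $L$. So \eqref{eq:Wick} is a finite $L$-linear combination of Taylor coefficients in $y$ of $\Theta(x_1y^{(1)},\dots,x_ny^{(n)})$. These are expressions in $x$ with polynomial scalar factors, and their Taylor coefficients lie in $\Kbf_i$ by the chain rule. Applying $\psi$ produces a $\kk(x)$-linear combination of them.
\end{proof}

Suppose that $\eps_1\eps_2\ne0$, and put $a_i[m]=h\sum_jC_{ji}(q^m,t^m)\mathsf b_j[m]$. On the vacuum Fock module, where all $\mathsf b_j[0]$ vanish, the screening currents of \cite[Section~3.2]{FR98} are
\begin{equation}\label{eq:screening}
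S_i^+(w)=e_i^+\,\no{\exp\sum_{m\ne0}\frac{a_i[m]w^{-m}}{q_i^m-q_i^{-m}}},\qquad
S_i^-(w)=e_i^-\,\no{\exp\sum_{m\ne0}\frac{a_i[m]w^{-m}}{t^{-m}-t^{m}}}.
\end{equation}
Here $e_i^+$ and $e_i^-$ shift the eigenvalue of $\mathsf b_i[0]$ by $-\eps_2$ and by $r_i\eps_1$, respectively. The screening operators are $S_i^\pm=\Res_wS_i^\pm(w)$.

\begin{prop}\label{prop:commute}
If $\eps_1\eps_2\ne0$, then every field in $\Kbf_i$ commutes with $S_i^+$ and $S_i^-$.
\end{prop}

\begin{proof}
This is clear for $Y_j^{\pm1}$ with $j\ne i$, and it holds for $U_i$ by Lemma~\ref{lem:criterion}(1). By \eqref{eq:Uproduct}, an $i$-block differs from an operator product of such fields by a nonzero scalar series, so it also commutes with $S_i^\pm$. Its matrix entries are Laurent polynomials, and we may take their Taylor coefficients.
\end{proof}

The converse, for $\beta\notin\QQ\cup\{\infty\}$, is Proposition~\ref{prop:rank1}(3). In that case Definition~\ref{def:W} agrees with the definition in \cite{FR98}.

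\section{Structure of the deformed \texorpdfstring{$W$}{W}-algebra}\label{sec:structure}

In this section, we parametrize $\Wbf_\eps$ by dominant fields, in a way that is compatible with specialization of the parameter. We then compute the characters of its elements.

\subsection{Integral form and dominant part}\label{subsec:integral}
Distinct points of $\Gamma$ may collide under specialization, so we replace Taylor coefficients by divided differences. Let $R=\Ocal[\![h]\!]$. Use the coordinate $x=1+hu$, and put $\bar a=(a-1)/h\in R$ for $a\in\Gamma_\gen$. Fix a sequence $a_0=1,a_1,a_2,\dots$ in which every element of $\Gamma_\gen$ occurs infinitely often. For other parameters we use its image under $\ev$.

Write $\oint$ for the sum of the residues in $u$ at the points $\bar a$, $a\in\Gamma$, and define
\begin{equation*}
\eta_{i,n}=\oint\frac{Y_i\at{1+hu}}{\pi_{n+1}(u)},\qquad\pi_n(u)=\prod_{k=0}^{n-1}(u-\bar a_k).
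\end{equation*}
Newton's interpolation formula reads
\begin{equation}\label{eq:Newton}
Y_i\at{1+hu}\equiv\sum_{n<N}\eta_{i,n}\pi_n(u)\pmod{\pi_N(u)}.
\end{equation}
For every parameter, the $\eta_{i,n}$ thus form a basis of the span of the $Y_{i,a}^{(n)}$. Put
\begin{equation*}
\Dbf_R=R[\eta_{i,n}],\qquad\Vbf_R=\Dbf_R[Y_{i,a}^{-1}]\subset\Vbf_\gen,\qquad\Dbf_\eps=\kk[Y_{i,a}^{(n)}].
\end{equation*}
Then $\Vbf_\eps=\kk\otimes_R\Vbf_R$ and $\Dbf_\eps=\kk\otimes_R\Dbf_R$.

By \eqref{eq:Newton}, each $Y_{i,a}$ is monic of degree one in $\eta_{i,0}$. Let $\Pi_iF$ be the polynomial part of $F$, viewed as a rational function of $\eta_{i,0}$. The $\Pi_i$ are commuting projections. They preserve weights and $\Vbf_R$, and they commute with $\ev$. The image of $\Pi_i$ consists of the fields in which no $Y_{i,a}^{-1}$ occurs; we call these \emph{$i$-dominant}. The \emph{dominant part} is the projection $\Pi=\Pi_1\cdots\Pi_\ell$ onto $\Dbf_\eps$.

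Put $x_k=1+hu_k$. Let $R_n$ be the localization of $R[u_1,\dots,u_n]$ at the elements
\begin{equation*}
(x_k-a)/h=u_k-\bar a,\qquad(x_k-ax_l)/h=u_k-au_l-\bar a\qquad(k\ne l,\ a\in\Gamma_\gen).
\end{equation*}
Note that $\xi_i(x_l/x_k)\in R_n$. In several variables, $\oint$ is applied first in $u_1$, then in $u_2$, and so on.

\begin{lem}\label{lem:integral}
Let $f\in R_n$, and let $M_1,\dots,M_n$ be Laurent monomials in the $Y_{j,a}$. Then $\oint f\,M_1\at{x_1}\cdots M_n\at{x_n}$ lies in $\Vbf_R$, and its formation commutes with $\ev$.
\end{lem}

\begin{proof}
Write $f=f'/\pi(u_1)$, where $\pi$ collects the denominators $u_1-\bar a$. Consider the ring $(R_{n-1}\otimes_R\Vbf_R)[u_1]/(\pi)$, with $R_{n-1}$ in the variables $u_2,\dots,u_n$. By \eqref{eq:Newton}, each $Y_j\at{ax_1}$ defines an element of this ring. It is invertible, because the product of its values at the roots of $\pi$ is a product of variables $Y_{j,b}$. The denominators of $f'$ are invertible for the same reason, since $\bar b-au_l-\bar a=-a(u_l-\overline{b/a})$. The first sum of residues is the coefficient of $u_1^{\deg\pi-1}$ in the reduced representative of $f'M_1\at{x_1}$. It lies in $R_{n-1}\otimes_R\Vbf_R$, and this description commutes with $\ev$. Now use induction on $n$.
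\end{proof}

\subsection{Rank one}

\begin{prop}\label{prop:rank1}
For every parameter, $\Pi_i:\Kbf_i\to\Pi_i\Vbf_\eps$ is bijective. Denote its inverse by $E_i$.
\begin{enumerate}[(1)]
\item If $D$ is $i$-dominant of weight $\nu$, then $E_iD-D$ has only weights $\nu-k\alpha_i$ with $1\le k\le\langle\nu,\alpha_i^\vee\rangle$.
\item $E_i$ maps $\Pi_i\Vbf_R$ into $\Vbf_R$ and commutes with $\ev$.
\item If $\beta\notin\QQ\cup\{\infty\}$, then every field commuting with $S_i^+$ lies in $\Kbf_i$.
\end{enumerate}
\end{prop}

\begin{proof}
For $D=Z\eta_{i,m_1}\cdots\eta_{i,m_n}$ with $Z\in\Vbf_\eps^{\ne i}$ and $m_1\le\dots\le m_n$, put
\begin{equation*}
\widetilde D=Z\oint\frac{\chi_{i,n}(x_1,\dots,x_n)}{\pi_{m_1+1}(u_1)\cdots\pi_{m_n+1}(u_n)}\in\Kbf_i,
\end{equation*}
and extend additively. The map $D\mapsto\widetilde D$ satisfies (1) by \eqref{eq:chi} and (2) by Lemma~\ref{lem:integral}. The map $D\mapsto\Pi_i\widetilde D-D$ lowers $\langle\nu,\alpha_i^\vee\rangle$, which is nonnegative on $i$-dominant fields, so it is locally nilpotent. We may therefore define $E_i$ by $E_i(\Pi_i\widetilde D)=\widetilde D$. This is a right inverse of $\Pi_i$ with values in $\Kbf_i$, and it satisfies (1) and (2). It remains to prove (3) and to show that $E_i$ maps onto $\Kbf_i$.

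Let $\beta\notin\QQ\cup\{\infty\}$, which includes the generic case, and let $F$ commute with $S_i^+$. Then $F'=F-E_i\Pi_iF$ commutes with $S_i^+$ and satisfies $\Pi_iF'=0$. By Lemma~\ref{lem:dominant}, a component of $F'$ of maximal weight is $i$-dominant. Hence $F'=0$. Together with Proposition~\ref{prop:commute}, this proves both claims for such $\beta$.

For an arbitrary parameter, Lemma~\ref{lem:integral} shows that each Taylor coefficient of an $i$-block is, up to a power of $h$, of the form $\ev(F)$ with $F\in\Vbf_R$ lying in the generic $\Kbf_i$. The identity $F=E_i\Pi_iF$ specializes by (2), so it holds on all of $\Kbf_i$.
\end{proof}

\subsection{Rank two}
In this subsection the parameter is generic and $i\ne j$. We say that $G$ has \emph{head} $D$ if $D$ has a single weight $\nu$ and $G-D$ has only weights $\nu-m\alpha_i-n\alpha_j$ with $m,n\ge0$ and $(m,n)\ne(0,0)$.

\begin{lem}\label{lem:rank2}
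Every element of $\Pi_i\Pi_j\Vbf_\gen$ of a single weight is the head of an element of $\Kbf_i\cap\Kbf_j$.
\end{lem}

\begin{proof}
We first construct $X_i,X_j\in\Kbf_i\cap\Kbf_j$ with heads $Y_{i,1}$ and $Y_{j,1}$. If $C_{ij}=0$, take $U_i$ and $U_j$. Otherwise we may assume that $C_{ji}=-1$ and $m=-C_{ij}\in\{1,2,3\}$. The fields needed are known \cite{FR98,BP}, and we verify that they satisfy Definition~\ref{def:W}.

Put $p=p_i$, so that $p_j=pq^{1-m}$. The sign $\doteq$ denotes equality up to a monomial in the $Y_{k,a}^{\pm1}$ with $k\ne i,j$. Let
\begin{equation*}
M_0=Y_{i,1},\qquad M_1=M_0A_{i,p}^{-1}\doteq Y_{i,p^2}^{-1}Y_{j,p},\qquad M_2=M_1A_{j,pp_j}^{-1}\doteq Y_{j,pp_j^2}^{-1}\prod_{s=1}^{m-1}Y_{i,p^2q^{-2s}} .
\end{equation*}
For $m=2$ let $M_3=M_2A_{i,p^3q^{-2}}^{-1}\doteq Y_{i,p^4q^{-2}}^{-1}$. For $m=3$ let $c=\xi_i(q^{-2})$ and
\begin{align*}
M_3&=M_2A_{i,p^3q^{-4}}^{-1}\doteq Y_{i,p^2q^{-2}}Y_{i,p^4q^{-4}}^{-1},&
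M_4&=M_3A_{i,p^3q^{-2}}^{-1}\doteq Y_{j,p^3q^{-2}}Y_{i,p^4q^{-2}}^{-1}Y_{i,p^4q^{-4}}^{-1},\\
M_5&=M_4A_{j,p^4q^{-4}}^{-1}\doteq Y_{j,p^5q^{-6}}^{-1}Y_{i,p^4q^{-6}},&
M_6&=M_5A_{i,p^5q^{-6}}^{-1}\doteq Y_{i,p^6q^{-6}}^{-1}.
\end{align*}
Define $X_i$, for $m=1,2,3$ respectively, to be
\begin{align*}
(M_0+M_1)+M_2&=M_0+(M_1+M_2),\\
(M_0+M_1)+(M_2+M_3)&=M_0+(M_1+M_2)+M_3,\\
(M_0+M_1)+(M_2+cM_3+M_4)+(M_5+M_6)&=M_0+(M_1+M_2)+cM_3+(M_4+M_5)+M_6 .
\end{align*}
Each group on the left is a $\Vbf_\gen^{\ne i}$-multiple of $1$, of some $U_i\at a$, or of $\chi_{i,2}(p^2q^{-4},p^2q^{-2})$. The last case uses $\xi_i(q^2)=0$. Each group on the right is a $\Vbf_\gen^{\ne j}$-multiple of $1$ or of some $U_j\at a$. Thus $X_i\in\Kbf_i\cap\Kbf_j$.

Apply Lemma~\ref{lem:fusion} to $X_i\at x*X_i\at y$, choosing $\psi$ with $\psi(f_{ii}(y/x))=1$. The resulting expression is
\begin{equation*}
M_0\at xM_0\at y+\xi_i(y/x)M_0\at xM_1\at y+\xi_i(x/y)M_1\at xM_0\at y+\cdots,
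\end{equation*}
where the omitted terms have weights below $2\omega_i-\alpha_i$. Take the constant term at $y=1$ and then the residue at $x=p^2$. Among the three displayed terms only the second has a pole there, and it is simple. We obtain an element of $\Kbf_i\cap\Kbf_j$ whose head is a nonzero multiple of $Y_{i,p^2}M_1\doteq Y_{j,p}$. Dividing by the scalar and by the suppressed monomial, and replacing $z$ by $z/p$, gives $X_j$.

Finally, let $k_1,\dots,k_n\in\{i,j\}$. Apply Lemma~\ref{lem:fusion} to $X_{k_1}\at{x_1}*\cdots*X_{k_n}\at{x_n}$, choosing $\psi$ to send the contraction of the heads to $1$. This shows that every Taylor coefficient of $Y_{k_1}\at{x_1}\cdots Y_{k_n}\at{x_n}$ is a head. The lemma follows, because $\Kbf_i\cap\Kbf_j$ is a module over $\Vbf_\gen^{\ne i}\cap\Vbf_\gen^{\ne j}$.
\end{proof}

\subsection{Arbitrary rank}
Put $\Wbf_R=\Wbf_\gen\cap\Vbf_R$.

\begin{thm}\label{thm:structure}
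For every parameter, $\Pi:\Wbf_\eps\to\Dbf_\eps$ is bijective. Its inverse $E$ maps $\Dbf_R$ onto $\Wbf_R$ and commutes with $\ev$. If $D$ has weight $\lambda$, then $ED-D$ has only weights $\mu<\lambda$. In particular, $\ev(\Wbf_R)$ spans $\Wbf_\eps$ over $\kk$.
\end{thm}

\begin{proof}
For a field $F$, put
\begin{equation*}
\Phi_{i,\mu}(F)=\sum_{k\ge1}\big(E_i\Pi_iF_{\mu+k\alpha_i}\big)_\mu .
\end{equation*}
Then $\Pi_i\Phi_{i,\mu}(F)=0$. By Proposition~\ref{prop:rank1}, $F$ lies in $\Kbf_i$ if and only if
\begin{equation}\label{eq:imu}
(1-\Pi_i)F_\mu=\Phi_{i,\mu}(F)
\end{equation}
for all $\mu$. In particular, a component of maximal weight of an element of $\Wbf_\eps$ is fixed by every $\Pi_i$. So $\Pi$ is injective on $\Wbf_\eps$.

Now let the parameter be generic, and let $D\in\Dbf_R$ have weight $\lambda$. Set $F_\lambda=D$, set $F_\mu=0$ unless $\mu\le\lambda$, and define recursively
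\begin{equation}\label{eq:recursion}
F_\mu=\sum_{i=1}^\ell\Pi_1\cdots\Pi_{i-1}\Phi_{i,\mu}(F)\in\Vbf_R\qquad(\mu<\lambda).
\end{equation}
If $F_\mu\ne0$ and $\mu<\lambda$, then by Proposition~\ref{prop:rank1}(1) the weight $\mu$ lies on a segment from $\nu$ to $s_i\nu$, where $\nu>\mu$ and $F_\nu\ne0$. By induction, $\mu$ lies in the convex hull of $\mathsf W\lambda$. Hence $F=\sum F_\mu$ is a finite sum. Moreover $\Pi F=D$, since $\Pi_i\Phi_{i,\mu}(F)=0$.

We prove \eqref{eq:imu} for all $i$ by descending induction on $\mu$. It is trivial unless $\mu<\lambda$. Fix $i\ne j$, and let $S$ be the set of weights $\mu+m\alpha_i+n\alpha_j\neq\mu$ with $m,n\ge0$. We claim that some $G\in\Kbf_i\cap\Kbf_j$ satisfies $G_\nu=F_\nu$ for all $\nu\in S$. Start with $G=0$, and let $\nu\in S$ be maximal with $F_\nu\ne G_\nu$. Both $F$ and $G$ satisfy \eqref{eq:imu} at $\nu$ for the indices $i$ and $j$, with the same right-hand sides. So $F_\nu-G_\nu$ is fixed by $\Pi_i$ and $\Pi_j$. By Lemma~\ref{lem:rank2}, we can add to $G$ an element of $\Kbf_i\cap\Kbf_j$ with this head. Only finitely many $\nu\in S$ satisfy $\nu\le\lambda$, so the process stops, which proves the claim.

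It follows that $\Phi_{i,\mu}(F)=(1-\Pi_i)G_\mu$ and $\Phi_{j,\mu}(F)=(1-\Pi_j)G_\mu$. Therefore
\begin{equation*}
(1-\Pi_j)\Phi_{i,\mu}(F)=(1-\Pi_i)\Phi_{j,\mu}(F)\qquad\text{for all }i,j .
\end{equation*}
Substituting this into \eqref{eq:recursion} gives
\begin{equation*}
(1-\Pi_j)F_\mu=\sum_i\Pi_1\cdots\Pi_{i-1}(1-\Pi_i)\Phi_{j,\mu}(F)=(1-\Pi)\Phi_{j,\mu}(F)=\Phi_{j,\mu}(F).
\end{equation*}
Thus $ED:=F$ lies in $\Wbf_R$. By Proposition~\ref{prop:rank1}(2), the equations \eqref{eq:imu} are preserved by $\ev$. For every parameter, $\kk\otimes_RE$ is therefore a right inverse of $\Pi:\Wbf_\eps\to\Dbf_\eps$. Together with injectivity, this proves the theorem.
\end{proof}

Let $T_i=E(Y_{i,1})$, and let $\Wbf_\eps^0\subset\Wbf_\eps$ be the subspace of fields without derivatives.

\begin{cor}\label{cor:classical}
Let $\eps_1\eps_2=0$. Then $\Wbf_\eps$ is the polynomial algebra on the Taylor coefficients of the $T_i\at x$, and $\Wbf^0_\eps$ is the polynomial algebra on the $T_i\at a$, $a\in\Gamma$.
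\end{cor}

\begin{proof}
Here $\xi_i=1$, so $\Kbf_i$ is the algebra generated by $\Vbf_\eps^{\ne i}$ and the Taylor coefficients of $U_i\at x$. Thus $\Wbf_\eps$ is an algebra containing the Taylor coefficients of the $T_i\at x$. The highest components of the monomials in these coefficients form a basis of $\Dbf_\eps$. Only finitely many dominant weights lie below a given one, so Theorem~\ref{thm:structure} gives the first claim.

Let $\delta$ be the algebra endomorphism that fixes the $Y_{i,a}$ and kills the $Y_{i,a}^{(n)}$ with $n>0$. It preserves each $\Kbf_i$. It also commutes with $\Pi_i$, since $\Pi_i$ can be computed by adding a variable $s$ to every $Y_{i,a}$, taking the polynomial part in $s$, and setting $s=0$. Hence $\delta T_i=T_i$ by injectivity of $\Pi$, and the second claim follows by applying $\delta$ to the first.
\end{proof}

For $t=1$, the algebra $\Wbf_\eps^0$ is the ring of $q$-characters with spectral parameters in $\Gamma$, and its polynomiality is known \cite{FR99,FM}. For the relation of both commutative cases to the difference Drinfeld--Sokolov reduction, see Zeitlin \cite{Ze} and the work of Francone and Leclerc discussed there.

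\subsection{Characters}
Let $\ch:\Vbf_\gen\to\kk[\Lambda]$ be the homomorphism that sends $Y_{i,a}$ to $e^{\omega_i}$ and kills the $Y_{i,a}^{(n)}$ with $n>0$. It sends $\eta_{i,n}$ to $\delta_{n,0}e^{\omega_i}$, so $\ch(\Vbf_R)=R[\Lambda]$.

\begin{prop}\label{prop:ch}
We have $\ch(\Wbf_R)=R[\Lambda]^{\mathsf W}$.
\end{prop}

\begin{proof}
By \eqref{eq:chi}, $\ch\chi_{i,n}=\sum_kc_{n,k}(x)\,e^{n\omega_i-k\alpha_i}$, where
\begin{equation*}
c_{n,k}(x)=\sum_{|I|=k}\ \prod_{a\notin I,\ b\in I}\xi_i(x_b/x_a).
\end{equation*}
We need the identity $c_{n,k}=c_{n,n-k}$, which goes back to Ruijsenaars \cite{R}, and we recall its proof by induction on $n$. The poles of $c_{n,k}$ along $x_a=x_b$ are at most simple and cancel by symmetry. The pole along $x_a=p_i^2x_b$ is at most simple, and on it $\xi_i(x_l/x_a)=\xi_i(x_b/x_l)$ for $l\ne a,b$. Its residue is therefore $c_{n-2,k-1}$, in the remaining variables, times a factor independent of $k$. By induction, $c_{n,k}-c_{n,n-k}$ has no such poles. Since $\xi_i(0)=\xi_i(\infty)=1$, this difference is constant, with value $\binom nk-\binom n{n-k}=0$.

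Thus $\ch(\Kbf_i)$ is fixed by $s_i$, and $\ch(\Wbf_R)\subset R[\Lambda]^{\mathsf W}$. For a dominant weight $\lambda=\sum\lambda_i\omega_i$, the character of $E(\prod_iY_{i,1}^{\lambda_i})$ is $e^\lambda$ plus lower terms. These invariant elements form an $R$-basis of $R[\Lambda]^{\mathsf W}$.
\end{proof}

\section{Limits of deformed fields}\label{sec:limit}

In this section, we expand deformed fields in $h$ and construct the product that will be used to remove poles.

\subsection{The \texorpdfstring{$h$}{h}-expansion and the limit}
Let $\mathcal Y$ be the state-field map of $\Vcal_\eps$, and put $v\{z\}=\mathcal Y(z^{\deg}v,z)$. The derivation $\theta=\partial+\deg$ of the polynomial algebra $\Vcal_\eps$ satisfies $(\theta v)\{z\}=z\partial_z\,v\{z\}$. Put $J_i=\kappa_i+b_i$. Since $\theta^nJ_i$ equals $\partial^nb_i$ plus terms of lower degree, the $\theta^nJ_i$ are free generators of $\Vcal_\eps$.

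Define a homomorphism of commutative $\kk$-algebras
\begin{equation*}
\iota:\Vbf_\eps\to\Vcal_\eps(\!(h)\!),\qquad\iota\big(Y_i\at x\big)=\exp\big(h\,x^\theta J_i\big).
\end{equation*}
Here $x^\theta=a^\theta(x/a)^\theta$ is expanded at $x=a\in\Gamma$, and $a^\theta$ converges $h$-adically. The field $F(z)$ is obtained from the normally ordered expression $\iota(F)\{z\}$ by writing $\mathsf b_i[n]$ in place of $b_i[n]$.

\begin{defn}
Put $\Vbf_h=\iota^{-1}(\Vcal_\eps[\![h]\!])$ and $\Wbf_h=\Wbf_\eps\cap\Vbf_h$. For $F\in\Vbf_h$, the \emph{limit} $\lim_{h\to0}F\in\Vcal_\eps$ is the constant term of $\iota(F)$.
\end{defn}

We identify deformed and undeformed Fock modules with the same highest weight in $\FF^\ell$ by matching monomials in the $\mathsf b_i[-n]$ with monomials in the $b_i[-n]$.

\begin{prop}\label{prop:limit}
Let $F,G\in\Vbf_h$ have limits $v,w$.
\begin{enumerate}[(1)]
\item On each Fock module, the Fourier modes of $F(z)$ have matrix entries in $\FF[\![h]\!]$ and reduce modulo $h$ to those of $v\{z\}$. Hence $F(z)G(z')$ tends to $v\{z\}w\{z'\}$.
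\item If $\eps_1\eps_2=0$, then the Poisson bracket of $F(z)$ and $G(z')$ tends to that of $v\{z\}$ and $w\{z'\}$.
\item If the parameter is generic and $F\in\Wbf_h$, then $v\in\Wcal_\gen$.
\end{enumerate}
\end{prop}

\begin{proof}
The relations \eqref{eq:qHeis} reduce to \eqref{eq:Heis} modulo $h$, with or without the factor $\eps_1\eps_2$. This gives (1), and together with the Leibniz rule it gives (2).

By \eqref{eq:screening}, $S_i^-$ reduces to $Q_i$ modulo $h$. In the situation of (3), Proposition~\ref{prop:commute} and (1) therefore give $[Q_i,v\{z\}]=0$. Apply this to the vacuum. Since $Q_i$ kills the vacuum and commutes with translation, we get $e^{z\partial}Q_iz^{\deg}v=0$. Hence $Q_iv=0$, and (W2) applies.
\end{proof}

To control the expansions we use the $R$-modules
\begin{equation*}
\Ecal_d=\Big\{\sum_nh^nv_n\in\Vcal_\Ocal(\!(h)\!)\Bigm|v_n\in\Vcal_\Ocal^{\le n+d}\text{ for all }n\Big\}=h^{-d}\Ecal_0 .
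\end{equation*}
Let $\hc:\Vcal_\Ocal\to\Ocal[J_1,\dots,J_\ell]$ be the homomorphism that fixes the $J_i$ and kills the $\theta^nJ_i$ with $n>0$. We extend it to series in $h$. It records the eigenvalue of the zero mode on highest weight vectors. We identify $J_i$ with $\omega_i$ in the target.

\begin{lem}\label{lem:E0}
We have $\iota(\Vbf_R)\subset\Ecal_0$, and $\iota$ commutes with $\ev$ on $\Vbf_R$. For $F\in\Vbf_R$, the series $\hc\iota(F)$ is obtained from $\ch F$ by the substitution $e^\lambda\mapsto\exp(h\lambda)$.
\end{lem}

\begin{proof}
The module $\Ecal_0$ is an $h$-adically closed subring. Write
\begin{equation*}
\iota\big(Y_i\at{1+hu}^{\pm1}\big)=\exp\Big(\pm\sum_{k\ge0}h^{k+1}u^k\binom\theta kJ_i\Big)=\sum_{k\ge0}c_k^\pm u^k .
\end{equation*}
Each $c_k^\pm$ lies in $\Ecal_0\cap h^k\Vcal_\Ocal[\![h]\!]$. Thus $\iota(Y_{i,a}^{-1})=\sum_kc_k^-\bar a^k$ and $\iota(\eta_{i,n})=\sum_kc_k^+\oint u^k/\pi_{n+1}(u)$ lie in $\Ecal_0$, because the last residue sums are polynomials in the $\bar a_l$. These formulas commute with $\ev$. The final claim follows from $\hc\iota(Y_i\at x)=\exp(hJ_i)$.
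\end{proof}

\subsection{A deformation of Zhu's product}
The contraction of $\sum_n\mathsf b_i[n](xz)^{-n}$ with $\sum_n\mathsf b_j[n]z^{-n}$ is
\begin{equation*}
G_{ij}(x)=\eps_1\eps_2\sum_{m>0}m\,\mathsf m_{ij}(hm)\,x^{-m}.
\end{equation*}
Its coefficient of $h^k$ is a multiple of $\sum_{m>0}m^{k+1}x^{-m}$, which is a polynomial of degree $k+2$ in $(x-1)^{-1}$. Put
\begin{equation*}
\Omega(x)=\sum_{i,j}\sum_{r,s\ge0}(-1)^s\big((x\partial_x)^{r+s}G_{ij}(x)\big)\frac{\partial}{\partial(\theta^rJ_i)}\otimes\frac{\partial}{\partial(\theta^sJ_j)} .
\end{equation*}
Thus $e^{\Omega(x)}$ is the operator of Wick's theorem for \eqref{eq:qHeis}. For $v,w\in\Vcal_\Ocal(\!(h)\!)$ define, order by order in $h$,
\begin{equation}\label{eq:circ}
v\circ_hw=\Res_{x=1}\frac{dx}{(x-1)^2}\operatorname{mult}\Big((x^\theta\otimes1)\,e^{\Omega(x)}(v\otimes w)\Big),\qquad x^\theta=\sum_{s\ge0}\binom\theta s(x-1)^s,
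\end{equation}
where $\operatorname{mult}$ is multiplication of polynomials. The same formula defines $\circ_h$ on $\Vcal_\eps(\!(h)\!)$, compatibly with $\ev$. This product preserves power series in $h$, so it is $h$-adically continuous. By Wick's theorem for \eqref{eq:Heis}, it reduces modulo $h$ to Zhu's product, which for homogeneous $v$ is
\begin{equation}\label{eq:Zhu}
v\circ w=\Res_{x=1}\frac{\mathcal Y(x^{\deg}v,x-1)w}{(x-1)^2}\,dx=(\partial v)_{(-1)}w+\sum_{k\ge1}\binom{\deg v}kv_{(k-2)}w .
\end{equation}

\begin{lem}\label{lem:circ}
We have $\Ecal_m\circ_h\Ecal_n\subset\Ecal_{m+n+1}$, and $\hc(v\circ_hw)=0$ for all $v,w$.
\end{lem}

\begin{proof}
Consider a term of $e^{\Omega(x)}$ that carries $h^k$ and removes generators of total degree $e$, where $\theta^rJ_i$ counts as $r+1$. Its pole at $x=1$ has order at most $e+k$. Only the terms of $x^\theta$ with $s\le e+k+1$ then contribute to \eqref{eq:circ}. So the total degree rises by at most $k+1$, which is the first claim.

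The map $\hc$ kills the ideal generated by the image of $\theta$, so only $s=0$ contributes to $\hc(v\circ_hw)$. In each order of $h$ the integrand is then $(x-1)^{-2}$ times a polynomial in $(x-1)^{-1}$, and its residue is zero.
\end{proof}

\begin{prop}\label{prop:closed}
For every parameter, the $h$-adic closure $\widehat\Wbf_\eps$ of $\iota(\Wbf_\eps)$ in $\Vcal_\eps(\!(h)\!)$ is stable under $\circ_h$.
\end{prop}

\begin{proof}
By continuity it is enough to treat $\iota(F)\circ_h\iota(F')$ with $F,F'\in\Wbf_\eps$. Write $F\at x*F'\at1=\sum_\alpha f_\alpha(x)F_\alpha\at xF'_\alpha$. Wick's theorem gives
\begin{equation*}
e^{\Omega(x)}\big(\iota F\otimes\iota F'\big)=\sum_\alpha f_\alpha(x)\,\iota F_\alpha\otimes\iota F'_\alpha .
\end{equation*}
Each $f_\alpha$ is a polynomial over $\kk$ in the series $\exp(\pm h^2G_{ij}(ax))$ and $(x\partial_x)^rG_{ij}(ax)$, $a\in\Gamma$. Since $G_{ij}(ax)=a^{x\partial_x}G_{ij}(x)$, it lies in $\FF[(x-1)^{-1}](\!(h)\!)$.

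The $\kk[x]$-span of the $f_\alpha$ is contained in $\FF[x,(x-1)^{-1}](\!(h)\!)$, and expansion at $x=\infty$ embeds it in $\kk(\!(x^{-1})\!)$. It is finitely generated and torsion-free, so it has a finite basis $\{g_\gamma\}$. Hence
\begin{equation*}
F\at x*F'\at1=\sum_\gamma g_\gamma(x)N_\gamma(x),
\end{equation*}
where the expressions $N_\gamma$ have polynomial scalar factors. The series $g_\gamma(x_1/x_2)$ are linearly independent over $\kk(x_1,x_2)$. Applying Lemma~\ref{lem:fusion} with functionals dual to them, we see that the Taylor coefficients $N_{\gamma,n}$ of $N_\gamma$ at $x=1$ lie in $\Wbf_\eps$. Now \eqref{eq:circ} becomes
\begin{equation*}
\iota(F)\circ_h\iota(F')=\sum_\gamma\sum_{n\ge0}\Big(\Res_{x=1}(x-1)^{n-2}g_\gamma(x)\,dx\Big)\,\iota(N_{\gamma,n}).
\end{equation*}
The residues lie in $\kk$ and tend to $0$ as $n\to\infty$, because each $h$-coefficient of $g_\gamma$ has a pole of finite order at $x=1$. The order of the pole of $\iota(N_{\gamma,n})$ in $h$ is bounded independently of $n$. So the sum converges to an element of $\widehat\Wbf_\eps$.
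\end{proof}

\section{The limit of the deformed \texorpdfstring{$W$}{W}-algebra}\label{sec:main}

In this section, we identify the image of the limit map.

\begin{thm}\label{thm:main}
For every simple Lie algebra $\gfr$ and every parameter $\eps$, the image of $\lim_{h\to0}:\Wbf_h\to\Vcal_\eps$ is $\Wcal_\eps$, and its kernel is $h\Wbf_h$. The limit respects operator products and, if $\eps_1\eps_2=0$, Poisson brackets, in the sense of Proposition~\ref{prop:limit}. If $\eps_1\eps_2=0$, then $\Wbf_\eps^0\cap\Wbf_h$ already maps onto $\Wcal_\eps$.
\end{thm}

We construct preimages over $\Ocal$ by induction on the degree, and specialize only at the end. Let $\Mcal$ be the smallest $R[h^{-1}]$-submodule of $\Vcal_\Ocal(\!(h)\!)$ that contains $\iota(\Wbf_R)$ and is stable under $\circ_h$. By Theorem~\ref{thm:structure}, Lemma~\ref{lem:E0} and Proposition~\ref{prop:closed},
\begin{equation}\label{eq:evM}
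\ev(\Mcal)\subset\widehat\Wbf_\eps\qquad\text{for every parameter}.
\end{equation}
For the generic parameter, \eqref{eq:evM} and Proposition~\ref{prop:limit}(3) give the following.
\begin{equation}\label{eq:leading}
\text{The lowest nonzero $h$-coefficient of an element of $\Mcal$ lies in $\Wcal_\Ocal$.}
\end{equation}

Given homogeneous elements $w_i$, a \emph{standard monomial} is a right-nested normally ordered product of elements $\partial^nw_i$. The factors are arranged by decreasing $n$, and for equal $n$ by increasing $i$.

\begin{prop}\label{prop:lift}
There are homogeneous elements $w_i\in\Wcal_\Ocal$ of degree $d_i$, $1\le i\le\ell$, such that the following holds for every $d\ge0$.
\begin{enumerate}[(1)]
\item The standard monomials of degree at most $d$ form an $\Ocal$-basis of $\Wcal_\Ocal^{\le d}$. They remain linearly independent under every $\ev$.
\item Each $v\in\Wcal_\Ocal^{\le d}$ is the constant term of some $\hat v\in\Mcal\cap\Ecal_d\cap\Vcal_\Ocal[\![h]\!]$. If $\hc(v)=0$, one can choose $\hat v$ with $\hc(\hat v)=0$.
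\end{enumerate}
\end{prop}

\begin{proof}
We argue by induction on $d$, constructing $w_i$ at the stage $d=d_i$. For $d=0$ we have $\Wcal_\Ocal^{\le0}=\Ocal$ and take $\hat v=v$. Assume the statements in degrees less than $d$.

\emph{Step 1: elements with prescribed $\hc$.} Let $P$ be a monomial in $P_1,\dots,P_\ell$ of degree $e\le d$. Let $\phi\in\CC[\Lambda]^{\mathsf W}$ be the average over $\mathsf W$ of $P(e^{\omega_1}-1,\dots,e^{\omega_\ell}-1)$. The substitution $e^\lambda\mapsto\exp(h\lambda)$ is $\mathsf W$-equivariant, so it takes $\phi$ to $h^eP+O(h^{e+1})$. By Proposition~\ref{prop:ch}, $\phi=\ch F$ for some $F\in\Wbf_R$. By Lemma~\ref{lem:E0}, the series $X=h^{-e}\iota(F)$ satisfies
\begin{equation}\label{eq:X}
X\in\Mcal\cap\Ecal_e,\qquad\hc(X)=P+O(h).
\end{equation}
Suppose that the lowest term of $X$ is $h^{-n}v$ with $n>0$. By \eqref{eq:leading} and \eqref{eq:X}, we have $v\in\Wcal_\Ocal^{\le e-n}$ and $\hc(v)=0$. The induction hypothesis gives a lift $\hat v\in\Mcal\cap\Ecal_{e-n}$ with $\hc(\hat v)=0$. Then $X-h^{-n}\hat v$ still satisfies \eqref{eq:X} and has a pole of smaller order. After finitely many steps we reach a power series $X_P$ satisfying \eqref{eq:X}. Its constant term $v_P$ lies in $\Wcal_\Ocal^{\le e}$ and has $\hc(v_P)=P$.

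A monomial in the $\partial^nb_i$ with $k$ factors is sent by $\hc$ to a polynomial of degree at most $k$. Moreover, $k$ is at most the degree of the monomial, with equality only when there are no derivatives. Hence the degree $e$ component of $v_P$ is $P(b_1,\dots,b_\ell)$ plus monomials with fewer than $e$ factors. For $d_i=d$, let $w_i\in\Wcal_\Ocal$ be the degree $d$ component of $v_{P_i}$.

\emph{Step 2: proof of (1).} Contractions reduce the number of factors. So the part of a standard monomial with the most factors is the corresponding commutative product of the $\partial^nP_i(b)$. The polynomials $\partial^nP_i(b)$ are algebraically independent: their Jacobian matrix with respect to the $\partial^nb_j$ is block triangular, with the Jacobian matrix of $P_1,\dots,P_\ell$ in each diagonal block. Thus the standard monomials of degree at most $d$ are linearly independent at every point of $\operatorname{Spec}\Ocal$, and they span a direct summand of $\Vcal_\Ocal^{\le d}$. This summand lies in $\Wcal_\Ocal^{\le d}$, and by (W1) its rank is $\dim\Wcal_\gen^{\le d}$. Hence it equals $\Wcal_\Ocal^{\le d}$.

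\emph{Step 3: a spanning set.} Let $\mathcal N_d$ be the $\Ocal$-span of the products $v\circ w$ with $v,w\in\Wcal_\Ocal$ homogeneous and $\deg v+\deg w+1\le d$. We claim that
\begin{equation}\label{eq:span}
\Wcal_\Ocal^{\le d}=\mathcal N_d+\sum_{\deg P\le d}\Ocal\,v_P .
\end{equation}
A standard monomial of degree $e\le d$ that contains some $\partial^nw_i$ with $n>0$ has the form $(\partial v)_{(-1)}w$. By \eqref{eq:Zhu}, it lies in $\mathcal N_d+\Wcal_\Ocal^{\le e-1}$. The other standard monomials of degree $e$ correspond to the monomials $P$ of degree $e$. Expand $v_P$ in the basis (1) and compare the parts with $e$ factors. This shows that $v_P$ is the standard monomial corresponding to $P$, plus standard monomials of the first kind and terms of lower degree. Induction on $e$ proves \eqref{eq:span}.

\emph{Step 4: proof of (2).} The element $v_P$ has the lift $X_P$. By the induction hypothesis and Lemma~\ref{lem:circ}, a generator $v\circ w$ of $\mathcal N_d$ has the lift $\hat v\circ_h\hat w\in\Mcal\cap\Ecal_d$, and $\hc$ kills this lift. By \eqref{eq:span}, every element of $\Wcal_\Ocal^{\le d}$ therefore has a lift. Since $\hc(\mathcal N_d)=0$ and the polynomials $\hc(v_P)=P$ are linearly independent, the kernel of $\hc$ on $\Wcal_\Ocal^{\le d}$ is $\mathcal N_d$. This gives the last assertion.
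\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\{m_\alpha\}$ be the standard monomials, and let $\hat m_\alpha\in\Mcal$ be lifts given by Proposition~\ref{prop:lift}. The elements $\ev(m_\alpha)$ lie in $\Wcal_\eps$ by (W3). They are linearly independent, so they form a basis of $\Wcal_\eps$ by (W1).

By \eqref{eq:evM}, there are fields $F_\alpha\in\Wbf_\eps$ with $\iota(F_\alpha)-\ev(\hat m_\alpha)\in h\Vcal_\eps[\![h]\!]$. Then $F_\alpha\in\Wbf_h$ and $\lim_{h\to0}F_\alpha=\ev(m_\alpha)$. So the image contains $\Wcal_\eps$.

For the opposite inclusion, take an element of $\Mcal$ and repeatedly subtract a lift of its lowest term, using \eqref{eq:leading}. This writes it as a convergent sum $\sum_\alpha c_\alpha\hat m_\alpha$, with $c_\alpha\in R[h^{-1}]$ tending to $0$. By Theorem~\ref{thm:structure}, any $F\in\Wbf_\eps$ is a $\kk$-linear combination of elements of $\ev(\Wbf_R)$. Hence
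\begin{equation*}
\iota(F)=\sum_\alpha c'_\alpha\ev(\hat m_\alpha),\qquad c'_\alpha\in\kk,\quad c'_\alpha\to0 .
\end{equation*}
If $F\in\Wbf_h$, the linear independence of the $\ev(m_\alpha)$ forces all $c'_\alpha$ to lie in $\FF[\![h]\!]$. Then $\lim_{h\to0}F$ is the finite sum $\sum_\alpha c'_\alpha(0)\ev(m_\alpha)\in\Wcal_\eps$.

The kernel is $h\Wbf_h$ because $\Wbf_\eps$ is a $\kk$-vector space. The statements on products and brackets are Proposition~\ref{prop:limit}(1) and (2).

Finally, let $\eps_1\eps_2=0$, and choose $a\in\Gamma\setminus\{1\}$. The algebra $\iota(\Wbf_\eps^0)$ is stable under $a^\theta$, and the series
\begin{equation*}
\theta=\frac1{\log a}\sum_{k\ge1}\frac{(-1)^{k-1}}k\,(a^\theta-1)^k
\end{equation*}
converges $h$-adically. So the closure of $\iota(\Wbf_\eps^0)$ is an algebra stable under $\theta$. By Corollary~\ref{cor:classical} it equals $\widehat\Wbf_\eps$, and the fields $F_\alpha$ above can be chosen in $\Wbf_\eps^0$.
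\end{proof}

\begin{ex}
Let $\gfr=\slf_2$, and drop the index from $p$, $\kappa$, $b$ and $J$. Then $T_1=Y_{1,1}+Y_{1,p^2}^{-1}$, where $p=e^{h\kappa}$ and $\kappa=(\eps_2-\eps_1)/2$. We have $\iota(T_1)=2+h^2(J^2-2\kappa\,\theta J)+O(h^3)$, so
\begin{equation*}
\lim_{h\to0}\frac{T_1-p-p^{-1}}{h^2}=b^2+(\eps_1-\eps_2)\,\partial b .
\end{equation*}
This is the familiar degeneration of the deformed Virasoro current \cite{SKAO}. For $\eps_1\eps_2\ne0$ the right-hand side is $\eps_1\eps_2$ times the Virasoro vector, and otherwise it is the classical Miura transform.
\end{ex}

\begin{ex}\label{ex:CS}
Let $\gfr=\slf_N$ and $\eps=(1,0)$. The difference parameter $e^{-h}$ of \cite{CS} is our $q^{-2}$. With $Y_0=Y_N=1$, the generators of the deformed Heisenberg algebra of \cite{CS} are given by
\begin{equation*}
z\mu_{jj}(z)=q^{N+1-2j}\,Y_j(q^{j-1}z)\,Y_{j-1}(q^{j-2}z)^{-1}.
\end{equation*}
The series $\mathsf E_{jj}$, defined there by $z\mu_{jj}(z)=1+hz\mathsf E_{jj}(z)$, equals $b_j-b_{j-1}$ modulo $h$, where $b_0=b_N=0$. So the two notions of limit agree. Under this substitution, $z^r$ times the $r$-th coefficient of the difference Miura operator becomes $q^{r(N-r)}T_r(q^{r-1}z)$. By Corollary~\ref{cor:classical}, these coefficients and their shifts generate $\Wbf^0_\eps$. The last assertion of Theorem~\ref{thm:main} thus gives, at the level of fields, the surjection of \cite[Theorem~1.2]{CS}.
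\end{ex}

\appendix
\section{Deformed screening operators}\label{app}

This appendix proves the two lemmas on screening operators used above. It does not depend on Sections~\ref{sec:structure}--\ref{sec:main}. Throughout, $\eps_1\eps_2\ne0$, the index $i$ is fixed, and
\begin{equation*}
\sigma=q_i^{-2},\qquad\tau=t^2,\qquad g_w(x)=\frac{w-\tau^{-1}x}{w-x},\qquad B(w)=\tau^{-1}A_i\at{p_iw}.
\end{equation*}
The factors of $B(w)$ with index $i$ are $Y_i\at wY_i\at{\sigma\tau w}$. Define $B_k(w)$ for $k\in\ZZ$ by $B_0=1$ and $B_{k+1}(w)=B_k(w)B(\sigma^kw)$. It has weight $k\alpha_i$. For a scalar function $g(x)$, let $F[g]$ be the result of substituting $g(x)Y_i\at x$ for $Y_i\at x$ in $F$.

\subsection{A residue criterion}

\begin{lem}\label{lem:criterion}
\mbox{}
\begin{enumerate}[(1)]
\item The field $U_i$ commutes with $S_i^+$ and $S_i^-$.
\item Let $\beta\notin\QQ\cup\{\infty\}$, let $F$ commute with $S_i^+$, and let $a\in\Gamma$. Then $\sum_{|k|\le K}B_k(w)F[g_{\sigma^kw}]$ is regular at $w=a$ for all large $K$.
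\end{enumerate}
\end{lem}

\begin{proof}
Put $\widetilde S(w)=tw\,S_i^+(twz)$. By \eqref{eq:screening}, $\widetilde S(\sigma w)=\no{\widetilde S(w)B(w)}$. The current $\widetilde S(w)$ commutes with $Y_j$ for $j\ne i$. Its contraction with $Y_i(xz)$, in either order, is an expansion of $g_w(x)$. The two orders correspond to the expansions at $w=\infty$ and $w=0$, so
\begin{equation}\label{eq:commutator}
[S_i^+,F(z)]=z\sum_{a\in\Gamma}\Res_{w=a}\no{\widetilde S(w)\,F[g_w]}\,\frac{dw}w .
\end{equation}
For $F=U_i$ there are simple poles at $w=1$ and $w=\sigma$. They contribute $z\no{\widetilde S(1)Y_i(z)}$ with the factors $1-\tau^{-1}$ and $\tau^{-1}(1-\tau)$, whose sum is zero. The computation for $S_i^-$ is the same, with $(q_i,t)$ replaced by $(t^{-1},q_i^{-1})$. This proves (1).

For (2), choose representatives of $\Gamma/\sigma^\ZZ$, including the given point. Grouping the poles in \eqref{eq:commutator} gives
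\begin{equation}\label{eq:grouped}
\sum_{a\in\Gamma/\sigma^\ZZ}\Res_{w=a}\no{\widetilde S(w)\sum_{|k|\le K}B_k(w)F[g_{\sigma^kw}]}\,\frac{dw}w=0 .
\end{equation}
Apply this to the vacuum and set $z=1$. Up to scalar factors, $Y_j\at x$ and $\widetilde S(w)$ become the exponentials of
\begin{equation*}
h\sum_{n>0}\mathsf b_j[-n]x^n\qquad\text{and}\qquad\sum_{n>0}\frac{a_i[-n]}{q_i^{-n}-q_i^n}(tw)^n .
\end{equation*}
Consider the Taylor coefficients of the former at the points of $\Gamma$ and those of the latter at the chosen representatives. We claim that these linear forms in the $\mathsf b_j[-n]$ are linearly independent.

Take a linear relation, and look at the coefficient of $\mathsf b_i[-n]$. The functions $n\mapsto n^ma^n$ are linearly independent. For each $m$ we thus obtain an identity in the group algebra $\kk[\Gamma]$ of the form
\begin{equation*}
\big([q_i]-[q_i^{-1}]\big)\phi_m=\big([p_i]+[p_i^{-1}]\big)[t]\,\psi_m ,
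\end{equation*}
where $\psi_m$ records the forms coming from $\widetilde S$ and is supported on the representatives. The left-hand side vanishes in $\kk[\Gamma/\sigma^\ZZ]$. There $[p_i]+[p_i^{-1}]$ is not a zero divisor, because $p_i$ has infinite order in $\Gamma/\sigma^\ZZ$. So all $\psi_m$ vanish. The rest of the relation is then trivial, again by the independence of the functions $n^ma^n$. This proves the claim.

Consequently, the corresponding Taylor coefficients of the exponentials are algebraically independent. In \eqref{eq:grouped}, the element of $\Vbf_\eps$ multiplying each Taylor coefficient of $\widetilde S$ must therefore vanish, which is (2).
\end{proof}

\subsection{Dominance of highest components}
The following proof uses a string of screening currents with spacing $\tau$. This device is suggested by the products of screening charges in \cite{KP1}.

\begin{lem}\label{lem:dominant}
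Let $\beta\notin\QQ\cup\{\infty\}$, and let $F\in\Vbf_\eps$ commute with $S_i^+$. If $F_{\mu+k\alpha_i}=0$ for all $k>0$, then $F_\mu$ is $i$-dominant.
\end{lem}

\begin{proof}
Fix $b\in\Gamma$; we show that $Y_{i,b}^{-1}$ does not occur in $F_\mu$. Put $b_j=\tau^{-j}b$. Since $F$ involves finitely many variables, we can choose $M\ge1$ such that $F$ involves no $Y_{i,b_M}^{(n)}$.

We have $B(w)[g_{w'}]=\gamma(w/w')B(w)$, where
\begin{equation*}
\gamma(y)=\frac{(1-\tau^{-1}y)(1-\sigma y)}{(1-y)(1-\sigma\tau y)},\qquad\gamma(y)\,\gamma(\sigma^{-1}y^{-1})=\tau^{-2}.
\end{equation*}
Define $\gamma_n$ for $n\in\ZZ$ by $\gamma_0=1$ and $\gamma_{n+1}(y)=\gamma_n(y)\gamma(\sigma^ny)$. For $k\in\ZZ^M$ put
\begin{equation*}
c_k(w_1,\dots,w_M)=\prod_{j<l}\tau^{-2k_l}\gamma_{k_j-k_l}(w_j/w_l).
\end{equation*}
These functions have three properties.
\begin{enumerate}[(a)]
\item Raising $k_j$ by one multiplies $c_k$ by $\prod_{l\ne j}\gamma(\sigma^{k_j-k_l}w_j/w_l)$.
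\item $c_k$ is regular at $(b_1,\dots,b_M)$.
\item $c_k$ vanishes on the line $w_j=\tau^{-j}v$ unless $k_1\le\dots\le k_M$.
\end{enumerate}
Property (a) follows from the functional equation of $\gamma$. For (b) and (c), recall that $\sigma$ and $\tau$ are multiplicatively independent. Hence, for $m\ge1$, the value $\gamma(\sigma^n\tau^m)$ is finite, and it is zero only for $(n,m)=(0,1)$.

For large $K$, consider
\begin{equation*}
\Sigma=\sum_{k\in\ZZ^M,\ |k_j|\le K}c_k(w)\prod_{j=1}^MB_{k_j}(w_j)\cdot F\Big[\prod_{j=1}^Mg_{\sigma^{k_j}w_j}\Big].
\end{equation*}
By (b), this is a power series in the variables $w_j-b_j$ divided by a monomial in them. Fix $j$ and the indices $k_l$ with $l\ne j$. By (a), the sum over $k_j$ equals
\begin{equation*}
c_k|_{k_j=0}\,\prod_{l\ne j}B_{k_l}(w_l)\cdot\Big(\sum_{|k_j|\le K}B_{k_j}(w_j)F[g_{\sigma^{k_j}w_j}]\Big)\Big[\prod_{l\ne j}g_{\sigma^{k_l}w_l}\Big].
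\end{equation*}
Expand this first in $w_j-b_j$. By Lemma~\ref{lem:criterion}(2), no negative powers occur. This holds for each $j$, so $\Sigma$ is a power series. Restrict it to the line $w_j=\tau^{-j}v$. We obtain a power series in $v-b$, to which, by (c), only the terms with $k_1\le\dots\le k_M$ contribute.

No term contains $Y_{i,b_M}^{-1}$. Indeed, $F$ does not, and $B_{k_j}(w_j)$ contains inverses of $Y_i$ only at the points $\sigma^sb_j$ and $\sigma^{s+1}\tau b_j$ with $s<0$. We may therefore substitute $(x-\tau^{-M}v)Y_i\at x$ for $Y_i\at x$ in each term, and the sum remains a power series in $v-b$. This substitution kills $Y_i\at{\tau^{-M}v}$, and hence all terms with $k_M>0$. In the surviving terms every $k_j$ is at most $0$.

Now take the component of weight $\mu$. The term indexed by $k$ involves $F_{\mu-(k_1+\dots+k_M)\alpha_i}$, so by hypothesis only $k=0$ contributes. Since
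\begin{equation*}
(x-\tau^{-M}v)\prod_{j=1}^Mg_{\tau^{-j}v}(x)=\tau^{-M}(x-v),
\end{equation*}
we conclude that $F_\mu[x-v]$ is regular at $v=b$.

Suppose that $F_\mu=Y_{i,b}^{-n}(H_0+Y_{i,b}H_1)$ with $n>0$, where $H_0\ne0$ does not involve $Y_{i,b}$ and $H_1$ does not involve $Y_{i,b}^{-1}$. Then
\begin{equation*}
F_\mu[x-v]=(b-v)^{-n}Y_{i,b}^{-n}\big(H_0[x-b]+O(v-b)\big).
\end{equation*}
The substitution $[x-b]$ sends $Y_{i,b}^{(m)}$ to $Y_{i,b}^{(m-1)}$ for $m\ge1$, and it is invertible on the variables at every other point. So $H_0[x-b]\ne0$, which contradicts regularity at $v=b$.
\end{proof}

\end{document}
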